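\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title{Baby skyrmions of every degree for a class of potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study baby Skyrme models whose potential $V(\phi_3)\ge0$ has a massive vacuum at $\phi_3=1$ and any number of other vacua. We prove that, for all positive couplings, the energy has a global minimiser in every degree, and that this minimiser is strictly bound against every break-up. The result covers the old and new baby Skyrme models and the potentials $\phi_3^2(1-\phi_3)$ and $\phi_3^2(1-\phi_3^2)$. No symmetry or regularity of the fields is assumed. We also show that minimisers of large degree are not hedgehogs if $V(-1)>0$. The same holds for the symmetric potential $\phi_3^2(1-\phi_3^2)$ in an explicit range of couplings. Hence the numerically suggested rule that symmetric potentials have hedgehog minimisers fails at large degree.
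\end{abstract}

\section{Introduction}

The baby Skyrme model is a planar field theory with values in $S^2$, whose configurations are labelled by an integer degree. Its multisolitons were computed for the old potential $1-\phi_3$ in \cite{psz} and for the new potential $1-\phi_3^2$ in \cite{weidig}. Eslami, Zakrzewski and Sarbishaei \cite{ezs} added the potentials $\phi_3^2(1-\phi_3)$ and $\phi_3^2(1-\phi_3^2)$, and found numerically that their solitons are bound up to degree eight. They concluded that hedgehogs minimise the energy if $V$ is even in $\phi_3$, and that the skyrmions separate if $V(-1)\neq0$. Later computations found chains and crystals at larger degree \cite{foster,leask}.

Much less has been proved. Lin and Yang \cite{ly,ly2} and Li and Zhu \cite{lz} obtained minimisers of degree $\pm1$ for particular potentials, under restrictions on the couplings. Recent existence results for related energies concern degree $\pm1$ \cite{li,woodward} or bounded domains \cite{mss}. The obstacle in higher degree is that a minimising sequence may fall apart. To exclude this one needs a strict binding inequality, as in Esteban's work on the nuclear Skyrme model \cite{esteban}.

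It is natural to look for this inequality in the force between distant solitons, which was calculated formally in \cite{psz}. Manton, Schroers and Singer \cite{mansch} pursued this programme in three dimensions. They proved that a soliton has a nonzero leading multipole, and that two solitons attract if their multipole orders differ by at most two. Their proof assumes H\"older continuous first derivatives, which the variational theory does not provide.

Here we complete the programme in the plane, for fields that are only known to have finite energy. This gives existence and strict binding in all degrees and for all couplings (Theorem~\ref{main}). To our knowledge this was open even for the old baby Skyrme model. We then examine the rule of \cite{ezs} at large degree (Theorem~\ref{shape}).

\section{The model and the class of potentials}

For $\phi:\R^2\to S^2$ put $J=\phi\cdot(\partial_x\phi\times\partial_y\phi)$. The static energy of \cite{ezs} is
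\begin{equation}
E(\phi)=\int\mathcal E(\phi)\,dx\,dy,\qquad
\mathcal E(\phi)=|\nabla\phi|^2+\kappa J^2+U(\phi_3),
\end{equation}
where $\kappa=2\theta_S$, $U=\theta_VV$ and $\theta_S,\theta_V>0$. We assume throughout that
\begin{equation}\label{class}
V\in C^2[-1,1],\qquad V\ge0,\qquad V(1)=0,\qquad V'(1)<0 .
\end{equation}
The four potentials named above satisfy \eqref{class}. The mass $m>0$ is defined by $m^2=-U'(1)/2$.

Let $e_3=(0,0,1)$. We work in the space
\[
\X=\{\phi:\R^2\to S^2:\ \phi-e_3\in H^1,\ J\in L^2\}.
\]
Fix a continuous function $\varrho$ on $S^2$ that has integral one and is supported in $\{\phi_3<0\}$. The degree is
\begin{equation}\label{deg}
Q(\phi)=\frac1{4\pi}\int J=\int\varrho(\phi)J\ \in\Z .
\end{equation}
Integrality and the second equality are classical for smooth maps that are constant near infinity. They extend to $\X$ because such maps approximate $\phi$ almost everywhere, with gradients converging in $L^2$ \cite{bc}. By \eqref{deg}, the part of a field lying in the northern hemisphere does not affect the degree. We put
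\[
E_n=\inf\{E(\phi):\phi\in\X,\ Q(\phi)=n\},
\]
and call $\phi\in\X$ a \emph{minimiser} if $E(\phi)=E_{Q(\phi)}$. A reflection shows that $E_{-n}=E_n$.

Near the vacuum we use the complex field $w=\phi_1+i\phi_2$. For $|w|\le\frac12$ write $[w]=(w,\sqrt{1-|w|^2})\in S^2$. For $\phi=[w]$ we have $|\nabla\phi_3|\le2|w||\nabla w|$, $|J|\le|\nabla w|^2$ and $U=m^2|w|^2+O(|w|^4)$. Therefore
\begin{equation}\label{quad}
-C|w|^4\le\mathcal E([w])-|\nabla w|^2-m^2|w|^2\le C(|w|^4+|\nabla w|^4).
\end{equation}
Here and below, $C$ and $c$ denote positive constants that may change from line to line. We write
\[
\|w\|_\Omega^2=\int_\Omega|\nabla w|^2+m^2|w|^2,\qquad
B(w,\eta)=\int\nabla w\cdot\nabla\eta+m^2w\eta .
\]
A hat denotes the unitary Fourier transform along a line, and $\omega=\sqrt{m^2+k^2}$. For $p\in H^1(\R)$ we put $K(p)=\int\omega^2|\hat p|^2dk$. Three technical results, Lemmas~\ref{ext}--\ref{scalar}, are proved in the Appendix.

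\section{Static solutions}

\begin{theorem}\label{main}
Let $V$ satisfy \eqref{class} and let $\theta_S,\theta_V>0$. Then $E_n$ is attained for every $n\in\Z$, and
\[
E_{k+l}<E_k+E_l\qquad\text{for all nonzero integers }k,l .
\]
\end{theorem}

In this section we prove the weak form of the inequality and find the behaviour of a minimiser at large distances. The proof of Theorem~\ref{main} is completed in Section~\ref{two}.

\subsection{Joining two fields}\label{join}

Let $\phi,\psi\in\X$. Suppose that the restrictions of $\phi-e_3$ to $x=t$ and of $\psi-e_3$ to $x=-t$ are small in $H^1(\R)$. On these lines $\phi=[p]$ and $\psi=[q]$, with $K(p)$ and $K(q)$ small. For $L\ge1$ let $h$ solve $\Delta h=m^2h$ in the strip $t<x<t+L$, with boundary values $p$ and $q$. By Lemma~\ref{ext}, $|h|\le\frac12$ and the following field belongs to $\X$:
\begin{equation}\label{glue}
\phi\#\psi=\begin{cases}\phi(x,y),&x<t,\\ [h],&t<x<t+L,\\ \psi(x-2t-L,y),&x>t+L.\end{cases}
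\end{equation}

Take $L=1$ and a sequence $t\to\infty$ along which both restrictions tend to zero in $H^1(\R)$. The energy in the strip tends to zero by \eqref{quad} and Lemma~\ref{ext}. The degree tends to $Q(\phi)+Q(\psi)$, and so eventually equals it. Hence
\begin{equation}\label{weak}
E_{k+l}\le E_k+E_l .
\end{equation}
In particular $E_n\le nE_1$ for $n\geq1$, and $E_n/n$ converges to its infimum as $n\to\infty$.

\subsection{A maximum principle}

Fix $0<\delta<\frac12$ such that $U'<0$ on $[\cos2\delta,1]$. Let $\cC$ be the closed cap of angular radius $\delta$ about $e_3$.

\begin{lemma}\label{max}
Let $\phi$ be a minimiser, and let $D$ be a disc or a half-plane with $\int_D|\nabla\phi|^2<4\pi$. If the trace of $\phi$ on $\partial D$ lies in $\cC$, then $\phi\in\cC$ almost everywhere in $D$.
\end{lemma}

\begin{proof}
Let $f$ be the angular distance from $e_3$. Define $\Pi:S^2\to\cC$ by keeping the longitude and replacing $f$ by $\min(f,(2\delta-f)^+)$. This map is $1$-Lipschitz and fixes $\cC$. It does not increase $U$, and it strictly decreases $U$ where $\delta<f\le2\delta$.

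Replace $\phi$ by $\Pi\circ\phi$ in $D$. Neither $|\nabla\phi|$ nor $|J|$ increases. The integral of $J$ changes by at most $2\int_D|J|\le\int_D|\nabla\phi|^2<4\pi$, so the degree is unchanged. By minimality, $\{\delta<f\le2\delta\}$ has measure zero in $D$. The $H^1_0(D)$ function $\min((f-\delta)^+,\delta)$ thus takes only the values $0$ and $\delta$, and so it vanishes.
\end{proof}

For the rest of this section $\phi$ is a minimiser. Choose four distant lines, parallel to the axes and surrounding the origin, on which $\phi-e_3$ is small in $H^1(\R)$. Applying Lemma~\ref{max} to the half-planes beyond them, we find $T$ such that $\phi\in\cC$ outside the disc of radius $T$.

\subsection{The field at large distances}

For $\alpha\in\R$ we use the coordinates $X=x\cos\alpha+y\sin\alpha$ and $Y=-x\sin\alpha+y\cos\alpha$. Let $\hat w_\alpha(t,k)$ be the Fourier transform in $Y$ of the trace of $w$ on $X=t$. Let $h_t$ be the $H^1$ solution of $\Delta h=m^2h$ in $X>t$ with this trace. Put
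\[
a(t)=\|w\|_{X>t},\qquad d(t)=\|w-h_t\|_{X>t},\qquad u(t)=\omega^{1/2}\hat w_\alpha(t,\cdot)\in L^2(dk).
\]

The function $h_t$ is orthogonal to $H^1_0(X>t)$, and $\|h_t\|_{X>t}=\|u(t)\|_2$. So $d(t)$ is the norm of the functional $B(w,\cdot)$ on $H^1_0(X>t)$; in particular $d$ is nonincreasing. Moreover
\begin{equation}\label{semi}
a(t)^2=\|u(t)\|_2^2+d(t)^2,\qquad
\|u(s)-e^{-\omega(s-t)}u(t)\|_2\le d(t)\quad(s\ge t).
\end{equation}
The second relation follows from the first, applied to $w-h_t$ on $X>s$.

The next estimate takes the place of a regularity theory.

\begin{lemma}\label{defect}
There is a constant $C$, independent of $\alpha$, $t$ and $\ell$, such that
\[
d(t)\le C\ell^{-1}a(t-\ell)^2\qquad\text{for }0<\ell\le1,\ t\ge T+\ell .
\]
\end{lemma}

\begin{proof}
Choose $s\in(t-\ell,t)$ such that the trace $p$ of $w$ on $X=s$ has $K(p)\le a(t-\ell)^2/\ell$. By Lemma~\ref{ext}, $|h_s|\le\sin\delta<\frac12$. Replacing $\phi$ by $[h_s]$ in $X>s$ preserves the degree. Minimality, \eqref{quad} and Lemma~\ref{ext} give
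\[
\|w\|_{X>s}^2-C\int_{X>s}|w|^4\le\|h_s\|_{X>s}^2+CK(p)^2 .
\]
The Sobolev inequality bounds the integral by $Ca(s)^4$. Hence $d(t)^2\le d(s)^2\le CK(p)^2+Ca(s)^4$.
\end{proof}

By \eqref{semi} and Lemma~\ref{defect},
\[
a(t+L)\le e^{-mL}a(t)+2d(t)\le\big(e^{-mL}+Ca(t-1)\big)\,a(t-1).
\]
Given $0<\mu<m$, choose $L$ with $mL>\mu(L+1)$. Since $a(t)\to0$ uniformly in $\alpha$, we get $a(t+L)\le e^{-\mu(L+1)}a(t-1)$ for large $t$. Thus, for every $\mu<m$,
\begin{equation}\label{decay}
a(t)\le Ce^{-\mu t},\qquad d(t)\le Ce^{-2\mu t}\qquad\text{uniformly in }\alpha .
\end{equation}

\begin{lemma}\label{far}
Suppose that \eqref{decay} holds for some $\mu\ge0.9m$, not necessarily less than $m$. Then there is a function $P(z)$, holomorphic in the strip $m\cosh(\operatorname{Im}z)<2\mu$, such that
\begin{equation}\label{asym}
\hat w_\alpha(t,k)=\frac{e^{-\omega t}}{2\omega}P(\alpha+i\beta_k)+O(te^{-2\mu t}),\qquad m\sinh\beta_k=-k,
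\end{equation}
as $t\to\infty$, uniformly for $\alpha\in\R$ and $\omega\le3\mu/2$.
\end{lemma}

\begin{proof}
Let $\chi_j$, $j\in\Z^2$, be a partition of unity by translates of a smooth function supported in the unit disc. Use the bound on $d$ in the direction of $j$. For locally Lipschitz $\eta$ it gives
\begin{equation}\label{source}
|B(w,\chi_j\eta)|\le Ce^{-2\mu|j|}\|\eta\|_{W^{1,\infty}(D_j)},
\end{equation}
where $D_j$ is the unit disc about $j$. Define
\[
P(z)=(2\pi)^{-1/2}\sum_jB\big(w,\chi_je^{m(x\cos z+y\sin z)}\big).
\]
For $z=\alpha+i\beta$ the exponent is $mX\cosh\beta+imY\sinh\beta$. By \eqref{source} the series converges locally uniformly in the stated strip. At $\beta=\beta_k$ the exponent is $\omega X-ikY$.

Let $\Gamma=e^{-\omega|X-t|-ikY}/(2\omega)$, so that $(-\Delta+m^2)\Gamma$ is the measure $e^{-ikY}dY$ on the line $X=t$. By \eqref{decay} we have $w\in W^{1,1}(\R^2)$, and hence
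\[
(2\pi)^{1/2}\hat w_\alpha(t,k)=B(w,\Gamma)=\sum_jB(w,\chi_j\Gamma).
\]
The difference $\Gamma-e^{\omega(X-t)-ikY}/(2\omega)$ vanishes for $X\le t$. For $X>t$, it and its gradient are at most $Ce^{\omega(X-t)}$. The error in \eqref{asym} is therefore at most
\[
C\sum_{|j|\ge t-1}e^{-2\mu|j|+\omega(|j|-t)}\le Cte^{-2\mu t}.\qedhere
\]
\end{proof}

We call $P$ the \emph{far field} of $\phi$. Taking $k=0$ gives $P(\alpha)=\lim_{t\to\infty}2me^{mt}\hat w_\alpha(t,0)$, so $P$ depends neither on $\mu$ nor on the partition. A rotation of the plane shifts its argument, and an iso-rotation $w\mapsto e^{i\chi}w$ multiplies it by $e^{i\chi}$.

\subsection{The far field does not vanish}

\begin{proposition}\label{nonzero}
If the far field of a minimiser vanishes for all real $\alpha$, then $\phi=e_3$ almost everywhere.
\end{proposition}

\begin{proof}
\emph{Step 1: the decay is faster than every exponential.}
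Suppose that \eqref{decay} holds for some $\mu\ge0.9m$. The function $P$ vanishes in its whole strip. By \eqref{asym}, the part of $u(t)$ with $\omega\le3\mu/2$ has norm $O(te^{-2\mu t})$. By \eqref{semi}, the norm $v(t)$ of the remaining part satisfies
\[
v(t+1)\le e^{-3\mu/2}v(t)+Ce^{-2\mu t}.
\]
So $v(t)\le Ce^{-3\mu t/2}$. These bounds are uniform in $\alpha$. By \eqref{semi} and Lemma~\ref{defect}, \eqref{decay} holds with $3\mu/2$ in place of $\mu$. By iteration it holds for every $\mu$.

\emph{Step 2: $w$ has bounded support.}
Fix $\alpha$ and suppose that $a(t)>0$ for all $t$. By Step 1, for each $\tau>0$ the continuous function $e^{\tau t}a(t)$ has a maximum on $[T,\infty)$, at some point $t_\tau$. For fixed $s$ and large $\tau$ we have $e^{\tau s}a(T)<e^{\tau(s+1)}a(s+1)$. Hence $t_\tau\to\infty$ as $\tau\to\infty$.

Take $\tau$ large and put $a_\tau=a(t_\tau)$. The choice of $t_\tau$, and Lemma~\ref{defect} with $\ell=1/\tau$, give
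\begin{equation}\label{tau}
a(t)\le a_\tau e^{-\tau(t-t_\tau)},\qquad
d(t)\le C\tau a_\tau^2e^{-2\tau(t-t_\tau)}\qquad(t\ge T+1/\tau).
\end{equation}
The constants in this step do not depend on $\tau$. Split $u=u_<+u_>$ at $\omega=3\tau/2$, and put $s_j=t_\tau+j/\tau$. By Step 1, $e^{\omega j/\tau}u_<(s_j)\to0$, so
\[
u_<(t_\tau)=\sum_{j\ge0}e^{\omega(j+1)/\tau}\big(e^{-\omega/\tau}u_<(s_j)-u_<(s_{j+1})\big).
\]
From \eqref{semi} and \eqref{tau} we obtain
\begin{align*}
\|u_<(t_\tau)\|_2&\le\sum_{j\ge0}e^{3(j+1)/2}d(s_j)\le C\tau a_\tau^2,\\
\|u_>(t_\tau)\|_2&\le e^{-3}a(t_\tau-2/\tau)+d(t_\tau-2/\tau)\le e^{-1}a_\tau+C\tau a_\tau^2 .
\end{align*}
Thus $a_\tau\le e^{-1}a_\tau+C\tau a_\tau^2$, which means that $a_\tau\ge c/\tau$.

Apply this with $2\tau$ in place of $\tau$. By \eqref{tau},
\[
\frac c{2\tau}\le a(t_{2\tau})\le a(T)e^{-\tau(t_{2\tau}-t_\tau)},
\qquad\text{so}\qquad t_{2\tau}-t_\tau\le\frac{\log(C\tau)}\tau .
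\]
The last bound is summable over $\tau=2^j$, which contradicts $t_\tau\to\infty$. So $a$ eventually vanishes in each direction. Using four directions, we find that $\phi=e_3$ outside a bounded set.

\emph{Step 3: the vacuum region has no boundary.}
Let $G$ be a component of the largest open set on which $\phi=e_3$ almost everywhere. Suppose that $G$ has a boundary point $x_0$. Every small circle about $x_0$ contains an arc in $G$. Since $\nabla\phi\in L^2$, there are arbitrarily small such circles on which $\phi$ is absolutely continuous and traces a curve of length less than $\delta$. This curve passes through $e_3$, so it lies in $\cC$. By Lemma~\ref{max}, $\phi\in\cC$ on a disc $D$ about $x_0$, which we may take as small as we wish.

In $D$ write $\phi=(\sin\xi,\cos\xi\sin b,\cos\xi\cos b)$ with $|\xi|,|b|\le\delta$. With $\nabla^\perp=(\partial_y,-\partial_x)$,
\[
\mathcal E=|\nabla\xi|^2+A\nabla b\cdot\nabla b+U(\cos\xi\cos b),\qquad
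A=\cos^2\xi\,\big(I+\kappa\,\nabla^\perp\xi\otimes\nabla^\perp\xi\big).
\]
Here $A\ge\frac12I$ and $\tr A\in L^1(D)$. Let $\eta\in H^1_0(D)$ be bounded, with $\int A\nabla\eta\cdot\nabla\eta<\infty$. For small $s$, replacing $b$ by $b+s\eta$ gives a field in $\X$ of the same degree. Differentiating the energy at $s=0$ yields
\[
\int_DA\nabla b\cdot\nabla\eta+\nu b\eta=0,\qquad
\nu=-\tfrac12U'(\phi_3)\cos\xi\,\frac{\sin b}b .
\]
We have $0\le\nu\le\max|U'|$, and $b=0$ on $D\cap G$. Lemma~\ref{scalar} gives $b=0$, that is $\phi_2=0$, in $D$. The same argument with $\phi_1$ and $\phi_2$ exchanged gives $\phi_1=0$. Hence $D\subset G$, a contradiction. So $G=\R^2$.
\end{proof}

\section{Different potentials}

\subsection{General comments}

A hedgehog of charge $n\ge1$ is a field with $w=\sin f(r)\,e^{\pm i(n\theta-\chi)}$ and $\phi_3=\cos f(r)$, where $f(0)$ is an odd multiple of $\pi$ and $f(\infty)=0$. Its energy is
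\begin{equation}\label{hedge}
E=2\pi\int_0^\infty\Big(f'^2+\frac{n^2\sin^2f}{r^2}(1+\kappa f'^2)+U(\cos f)\Big)r\,dr .
\end{equation}
Replacing $f$ by $\arccos(\cos f)$ preserves \eqref{hedge}, so we assume $0\le f\le\pi$. Let $H_n$ be the infimum of \eqref{hedge}, and put $g=\sqrt{2\theta_S\theta_V}$.

\begin{theorem}\label{shape}
(a) If $V(-1)>0$, then $H_n\ge cn^{4/3}$.

(b) If $V=\phi_3^2(1-\phi_3^2)$, then
\begin{equation}\label{compare}
\liminf_{n\to\infty}\frac{H_n}{8\pi n}\ge\sqrt{1+\frac{8g}9},\qquad
\lim_{n\to\infty}\frac{E_n}{8\pi n}\le1+\frac g{40^{1/4}} .
\end{equation}
In case (a), and in case (b) with $g^2\le\frac13$, no minimiser of sufficiently large degree is a hedgehog.
\end{theorem}

The last assertion follows from the bounds. In case (a) we use $E_n\le nE_1$. In case (b), the first bound in \eqref{compare} exceeds the second when $\frac89>2\cdot40^{-1/4}+40^{-1/2}g$. For $g^2\le\frac13$ the right side is less than $0.887$. We now prove the bounds.

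\subsection{$V(-1)>0$}

This case includes $1-\phi_3$ and $\phi_3^2(1-\phi_3)$. Choose $\epsilon>0$ such that $U(\cos f)\ge\frac12U(-1)$ for $f\ge\pi-\epsilon$. Let $r_1$ be the first radius at which $f=\pi-\epsilon$. Using $1+\kappa f'^2\ge2\sqrt\kappa|f'|$ on $(0,r_1)$, we get
\[
E\ge\frac\pi2U(-1)\,r_1^2+\frac{4\pi\sqrt\kappa\,n^2}{r_1}\int_0^\epsilon\sin^2s\,ds .
\]
Minimising over $r_1$ proves (a).

\subsection{$V=\phi_3^2(1-\phi_3^2)$}

\paragraph{Rings.}
With $s=n\log r$ and $\lambda=n^2/r^2$, formula \eqref{hedge} becomes
\[
E=2\pi n\int\Big(f_s^2(1+\kappa\lambda\sin^2f)+\sin^2f\,(1+\theta_V\lambda^{-1}\cos^2f)\Big)ds .
\]
It is enough to consider hedgehogs with $E\le Cn$. Fix $0<\epsilon<\pi/2$. There is an interval $I$ on which $f$ passes from $\pi-\epsilon$ to $\epsilon$ while staying between these values. Its length is at most $C/\sin^2\epsilon$. So $\lambda$ varies on $I$ by a factor $e^{2|I|/n}=1+o(1)$.

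Freeze $\lambda$ at one end of $I$, and put $\gamma_1=\kappa\lambda$ and $\gamma_2=\theta_V/\lambda$. Then $\gamma_1\gamma_2=g^2$. The inequality of the arithmetic and geometric means gives, with $z=\cos f$,
\[
\frac E{8\pi n}\ge(1-o(1))\int_0^{\cos\epsilon}\sqrt{\big(1+\gamma_1(1-z^2)\big)\big(1+\gamma_2z^2\big)}\,dz .
\]
The integrand is concave as a function of $z^2$, so it is at least $(1-z^2)\sqrt{1+\gamma_1}+z^2\sqrt{1+\gamma_2}$. The integral is therefore at least $\cos^3\epsilon$ times
\[
\tfrac23\sqrt{1+\gamma_1}+\tfrac13\sqrt{1+\gamma_2}
\ \ge\ \sqrt{1+\tfrac19\big(2\sqrt{\gamma_1}+\sqrt{\gamma_2}\big)^2}
\ \ge\ \sqrt{1+\tfrac89g}.
\]
The first step is the triangle inequality in $\R^2$. Letting $n\to\infty$ and then $\epsilon\to0$ proves the first bound in \eqref{compare}.

\paragraph{Lattices.}
Elliptic functions are standard trial fields for planar crystals; see for example \cite{ward}. We use the lemniscatic sine $W$, which is elliptic of order two and satisfies $W'^2=1-W^4$. Put
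\[
w=\frac{2W}{1+|W|^2},\qquad\phi_3=\frac{1-|W|^2}{1+|W|^2},\qquad W=W\big((x+iy)/\ell\big).
\]
This smooth periodic field covers the sphere twice on each cell. It has $|\nabla\phi|^2=2|J|$ and $|J|=4\rho/\ell^2$, where
\[
\rho=\frac{|1-W^4|}{(1+|W|^2)^2},\qquad
\rho^2=\phi_3^2+\tfrac14(1-\phi_3^2)^2\sin^2(2\arg W).
\]

Let $\langle\cdot\rangle$ denote the average over $S^2$. By a change of variables, the energy of one cell is
\[
16\pi+8\pi\Big(\frac{4\kappa}{\ell^2}\langle\rho\rangle+\frac{\theta_V\ell^2}4\langle V/\rho\rangle\Big).
\]
Its minimum over $\ell$ is $16\pi\big(1+g\sqrt{\langle\rho\rangle\langle V/\rho\rangle}\big)$. Now $\langle\rho\rangle^2\le\langle\rho^2\rangle=\frac13+\frac1{15}=\frac25$. Also $\rho\ge|\phi_3|$, so $\langle V/\rho\rangle\le\langle|\phi_3|(1-\phi_3^2)\rangle=\frac14$. The energy of a cell is thus at most $16\pi(1+40^{-1/4}g)$.

Take a block of $N\times N$ cells. The image of all the cell edges is a fixed compact null set, so it omits an open disc of $S^2$. On the complement of that disc, the inclusion into $S^2$ is Lipschitz homotopic to the constant $e_3$. Apply this homotopy across a collar of unit width around the block, and put $\phi=e_3$ outside. The collar contributes $O(N)$ to the energy and to $\int|J|$. We obtain fields in $\X$ with
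\[
|Q|=2N^2+O(N),\qquad E\le16\pi N^2(1+40^{-1/4}g)+O(N).
\]
This proves the second bound in \eqref{compare}, and Theorem~\ref{shape}. \qed

\section{The interaction of two multiskyrmions}\label{two}

\begin{proposition}\label{bind}
If $E_k$ and $E_l$ are attained and $k,l\ne0$, then $E_{k+l}<E_k+E_l$.
\end{proposition}

\begin{proof}
Let $\phi$ and $\psi$ be minimisers of these degrees, with far fields $P$ and $\tilde P$. By Proposition~\ref{nonzero} we can rotate them so that $P(0)\ne0$ and $\tilde P(\pi)\ne0$. We then iso-rotate $\psi$ so that
\[
S=P(0)\overline{\tilde P(\pi)}>0 .
\]

Put $\mu=0.9m$. By \eqref{decay} there are arbitrarily large $t$ for which the traces $p,q$ of Section~\ref{join} satisfy $K(p)+K(q)\le Ce^{-2\mu t}$. Form the field \eqref{glue} with $L=t$. The two discarded half-planes and the inserted strip are mapped to the northern hemisphere, so the degree is $Q(\phi)+Q(\psi)$.

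By \eqref{quad}, \eqref{semi} and \eqref{decay}, the discarded energy is at least
\[
\int\omega(|\hat p|^2+|\hat q|^2)\,dk-Ce^{-4\mu t}.
\]
By \eqref{quad} and Lemma~\ref{ext}, the inserted energy exceeds \eqref{strip} by at most $Ce^{-4\mu t}$. Since $\coth(\omega t)-1\le Ce^{-2mt}$, we obtain
\begin{equation}\label{inter}
E(\phi\#\psi)-E(\phi)-E(\psi)\le-2\operatorname{Re}\int\frac{\omega\,\hat p\,\overline{\hat q}}{\sinh\omega t}\,dk+Ce^{-3.6mt}.
\end{equation}

The range $\omega>3\mu/2$ contributes at most $Ce^{-3\mu t/2}e^{-2\mu t}=Ce^{-3.15mt}$, by the Cauchy--Schwarz inequality. In the remaining range, Lemma~\ref{far} gives
\[
\hat p=\frac{e^{-\omega t}}{2\omega}P(i\beta_k)+O(te^{-2\mu t}),\qquad
\hat q=\frac{e^{-\omega t}}{2\omega}\tilde P(\pi-i\beta_k)+O(te^{-2\mu t}).
\]
The error terms contribute $O(te^{-3.8mt})$. To the main term we apply Laplace's method at $k=0$, where $\omega=m+k^2/(2m)+O(k^4)$. The right side of \eqref{inter} is then
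\[
-\big(S+o(1)\big)\sqrt{\frac{2\pi}{3mt}}\;e^{-3mt},
\]
which is negative for large $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The vacuum attains $E_0$, so let $n\ne0$. Lemma~\ref{split} gives fields $\phi^1,\dots,\phi^M\in\X$ whose degrees $k_i$ add up to $n$, with $\sum E(\phi^i)\le E_n$. Discard those of degree zero. By \eqref{weak},
\[
E_n\le\sum_iE_{k_i}\le\sum_iE(\phi^i)\le E_n .
\]
So each $\phi^i$ is a minimiser. If two or more remain, \eqref{weak} and Proposition~\ref{bind} give
\[
E_n\le E_{k_1+k_2}+\sum_{i>2}E_{k_i}<\sum_iE_{k_i}=E_n,
\]
which is impossible. Hence a single field remains, and it attains $E_n$. All the infima are now attained, so Proposition~\ref{bind} applies to every pair of nonzero degrees.
\end{proof}

\section{Further comments and conclusions}

For each of the four potentials compared in \cite{ezs}, the ground state of every degree exists and all its ionisation energies are positive. In particular $E_{2n}<2E_n$, so no finite cluster has the lowest energy per skyrmion. Additional vacua do not affect these conclusions. What matters is the vacuum at infinity, and some condition on it is needed: in the holomorphic model, where $V'(1)=0$, the skyrmions do not bind \cite{lpz}.

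The shapes are more sensitive to the potential. Table 2 of \cite{ezs} treats $V=\phi_3^2(1-\phi_3^2)$ with a factor $\frac12$ in the sigma model term, $\theta_S=0.2$ and $\theta_V=0.05$. After doubling that energy we have $g^2=0.08$, and the tabulated energy per skyrmion is our $E/(8\pi n)$. By \eqref{compare}, large hedgehogs have more than $1.118$ per skyrmion, while the minimisers have less than $1.113$. This is compatible with the computations for $n\le8$. It shows, however, that neither evenness of $V$ nor $V(-1)=0$ makes hedgehogs minimal in all degrees.

We have not proved that the minimisers are smooth, nor found the degree at which hedgehogs cease to be minimal. We also leave open whether hedgehogs are minimal in all degrees for $V=1-\phi_3^2$.

\section{Appendix}

\paragraph{Linear extensions}

\begin{lemma}\label{ext}
Let $p,q\in H^1(\R)$.

(a) The $H^1$ solution of $\Delta h=m^2h$ in $x>0$ with trace $p$ satisfies $|h|\le\sup|p|$ and $\int|h|^4+|\nabla h|^4\le CK(p)^2$.

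(b) Let $L\ge1$ and $K=K(p)+K(q)$. The $H^1$ solution in $0<x<L$ with traces $p$ and $q$ satisfies $|h|^2\le CK$ and $\int|h|^4+|\nabla h|^4\le CK^2$, with $C$ independent of $L$. Moreover
\begin{equation}\label{strip}
\|h\|^2_{0<x<L}=\int\omega\Big(\coth(\omega L)\,(|\hat p|^2+|\hat q|^2)-\frac{2\operatorname{Re}(\hat p\,\overline{\hat q})}{\sinh\omega L}\Big)dk .
\end{equation}
\end{lemma}

\begin{proof}
In the two cases we have, respectively,
\[
\hat h=e^{-\omega x}\hat p,\qquad
\hat h=\frac{\hat p\sinh\omega(L-x)+\hat q\sinh\omega x}{\sinh\omega L}.
\]
Formula \eqref{strip} follows by integration by parts in $x$. The bound on $|h|$ is the maximum principle in (a), and follows from $|\hat h|\le|\hat p|+|\hat q|$ in (b).

Suppose that $|\hat v(x,k)|\le e^{-\omega x}\gamma(k)$ for $x>0$. The embedding $H^{1/4}(\R)\subset L^4(\R)$ and the Cauchy--Schwarz inequality give
\[
\int|v|^4\le C\int_0^\infty\|\hat v(x)\|_2^2\,\|\omega^{1/2}\hat v(x)\|_2^2\,dx\le C\|\gamma\|_2^4 .
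\]
The parts of $h$ and $\nabla h$ that come from $p$ are of this type, with $\gamma=C\omega|\hat p|$. The parts that come from $q$ are treated in the same way after a reflection.
\end{proof}

\paragraph{Minimising sequences}

The following is a concentration--compactness argument of the kind used in \cite{lions,ly}.

\begin{lemma}\label{split}
For $n\ne0$ there are finitely many $\phi^i\in\X$ with $\sum Q(\phi^i)=n$ and $\sum E(\phi^i)\le E_n$.
\end{lemma}

\begin{proof}
We first bound the area that other vacua can occupy. Put $\Phi(z)=\int_z^1\sqrt U$. For $\phi\in\X$ we have $\Phi(\phi_3)\in W^{1,1}(\R^2)$, and
\[
\|\Phi(\phi_3)\|_2\le\|\nabla\Phi(\phi_3)\|_1\le E(\phi).
\]
So $\{\phi_3<\cos2\delta\}$ has area at most $CE(\phi)^2$. On its complement $|\phi-e_3|^2\le CU$. Thus, along a minimising sequence $\phi_j$ of degree $n$, the norms $\|\phi_j-e_3\|_{H^1}$ and $\|J_j\|_2$ are bounded.

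Tile the plane by unit squares. Call a square $\Sigma$ heavy if $\int_\Sigma|\phi_j-e_3|^2\ge\epsilon$. There are at most $C/\epsilon$ heavy squares. Let $\Omega_j$ be the union of the others. Summing the inequality $\|v\|_{L^4(\Sigma)}^4\le C\|v\|_{L^2(\Sigma)}^2\|v\|_{H^1(\Sigma)}^2$ gives $\int_{\Omega_j}|\phi_j-e_3|^4\le C\epsilon$. The part of $\Omega_j$ mapped to the southern hemisphere therefore has area at most $C\epsilon$, and
\[
\int_{\Omega_j}|\varrho(\phi_j)J_j|\le C\sqrt\epsilon .
\]
Fix $\epsilon$ so that the right side is at most $\frac12$.

Pass to a subsequence on which the number of heavy squares is constant, and the displacement between any two of them is either constant or tends to infinity. This groups them into finitely many clusters. Translate each cluster to the origin. After a further extraction, the translated fields converge to limits $\phi^i$, almost everywhere and with weak $H^1$ convergence of $\phi_j-e_3$.

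The $2\times2$ minors of the gradient have divergence form, so they converge in distributions. They are the components of $\partial_x\phi_j\times\partial_y\phi_j=J_j\phi_j$, which is bounded in $L^2$. Hence they converge weakly in $L^2$, and so does $J_j$. In particular $\phi^i\in\X$.

Let $D_R$ be the disc of radius $R$ about the origin. For large $R$, lower semicontinuity and \eqref{deg} give
\[
\sum_i\int_{D_R}\mathcal E(\phi^i)\le E_n,\qquad
\Big|n-\sum_i\int_{D_R}\varrho(\phi^i)J(\phi^i)\Big|\le\frac12 .
\]
Let $R\to\infty$ and use the integrality of the degrees.
\end{proof}

\paragraph{Unique continuation}

For bounded coefficients, unique continuation in the plane is proved with a positive multiplier and a stream function; see \cite{aless}. Our coefficients are only integrable. We combine that reduction with the $\log\log$ estimate from the theory of mappings of finite distortion \cite{vm,oz}.

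Let $D$ be a disc, and let $A$ be a measurable symmetric matrix field with $A\ge\frac12I$ and $\tr A\in L^1(D)$. Put
\[
\W=\Big\{\eta\in H^1(D):\int_DA\nabla\eta\cdot\nabla\eta<\infty\Big\},\qquad\W_0=\W\cap H^1_0(D).
\]
These are Hilbert spaces of real functions. They are closed under truncation, the truncations of a function converge to it, and $\W\cap L^\infty$ is an algebra.

\begin{lemma}\label{scalar}
Let $\nu$ be measurable, with $0\le\nu\le M$ and $8M|D|\le1$. Suppose that $b\in\W\cap L^\infty$ satisfies
\begin{equation}\label{beq}
\int_DA\nabla b\cdot\nabla\eta+\nu b\eta=0\qquad\text{for all }\eta\in\W_0\cap L^\infty .
\end{equation}
If $b$ vanishes on a nonempty open set, then $b=0$ in $D$.
\end{lemma}

\begin{proof}
\emph{A positive solution.}
The Lax--Milgram theorem gives $p\in1+\W_0$ that solves \eqref{beq} for all $\eta\in\W_0$. Testing with $(p-1)^+$ shows that $p\le1$.

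For $s\ge0$ put $\eta_s=(1-p-s)^+$, $I(s)=\int\eta_s$ and $N(s)=|\{\eta_s>0\}|$. Then $I'=-N$ almost everywhere. Testing with $\eta_s$ gives $\|\nabla\eta_s\|_2^2\le2MI$. By the Sobolev inequality,
\[
I\le N^{1/2}\|\eta_s\|_2\le N^{1/2}\|\nabla\eta_s\|_1\le N\sqrt{2MI}.
\]
So $\sqrt{I(0)}\le\sqrt{2M}\,|D|$, and $-(\sqrt I)'\ge1/(2\sqrt{2M})$ as long as $I>0$. Hence $I(4M|D|)=0$, and $p\ge\frac12$.

Put $\beta=b/p\in\W$ and $\sigma=p^2A\nabla\beta$. Test the equation for $b$ with $p\eta$, test the equation for $p$ with $b\eta$, and subtract. This gives
\begin{equation}\label{divfree}
\int_D\sigma\cdot\nabla\eta=0
\end{equation}
for bounded $\eta\in\W_0$, and then by truncation for all $\eta\in\W_0$.

\emph{A stream function.}
Let $\mathcal H$ be the Hilbert space of vector fields $v$ with $\int A^{-1}v\cdot v<\infty$. It contains $\sigma$, and it embeds in $L^1$ because $\tr A\in L^1$. We claim that $\sigma$ lies in the closure of $\nabla^\perp C^\infty(\overline D)$ in $\mathcal H$.

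Every bounded functional on $\mathcal H$ has the form $v\mapsto\int G\cdot v$, with $\int AG\cdot G<\infty$. Suppose that it annihilates $\nabla^\perp C^\infty(\overline D)$. Then the extension of $G\in L^2$ by zero is curl-free in $\R^2$. So $G=\nabla\eta$ with $\eta\in H^1_0(D)$, and thus $\eta\in\W_0$. By \eqref{divfree} the functional annihilates $\sigma$, which proves the claim.

We can therefore choose smooth $\psi_j$ with $\nabla^\perp\psi_j\to\sigma$ in $\mathcal H$ and, after adding constants, $\psi_j\to\psi$ in $W^{1,1}(D)$. On a disc where $b=0$ the function $\psi$ is constant, and we normalise it to be zero there. Put $F=(\beta,\psi)$ and $F_j=(\beta,\psi_j)$. Then
\[
\det\nabla F_j=\nabla\beta\cdot\nabla^\perp\psi_j\ \longrightarrow\ \cJ:=p^2A\nabla\beta\cdot\nabla\beta\qquad\text{in }L^1 .
\]
Since $|\nabla\beta|^2\le8\cJ$ and $|\sigma|^2\le(\tr A)\cJ$, we have
\[
|\nabla F|^2\le\Lambda\cJ,\qquad\Lambda=8+\tr A\in L^1 .
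\]

Let $Z\in C_c^\infty(\R^2,\R^2)$ and $\eta\in C_c^\infty(D)$. The $H^1$ maps $F_j$ satisfy the usual Jacobian identity
\[
\int\eta^2(\Div Z)(F_j)\det\nabla F_j=-\int\nabla(\eta^2)\cdot\operatorname{adj}(\nabla F_j)Z(F_j).
\]
Passing to the limit along a subsequence that converges almost everywhere, we obtain
\begin{equation}\label{cacc}
\int\eta^2(\Div Z)(F)\,\cJ\le2\int|\eta||\nabla\eta||Z(F)|\sqrt{\Lambda\cJ}.
\end{equation}

\emph{The $\log\log$ estimate.}
Let $\chi$ be a smooth cut-off on $\R^2$, equal to one for $|v|\le\frac14$ and supported in $|v|<\frac12$. For $0<\epsilon<\frac1{100}$ put
\[
G_\epsilon(v)=\chi(v)\log\log\frac1{|v|^2+\epsilon},\qquad Z=-\nabla G_\epsilon .
\]
The function $-\log(|v|^2+\epsilon)$ is superharmonic, so $\Div Z\ge|Z|^2$ for $|v|\le\frac14$. For $|v|\ge\frac14$, the first two derivatives of $G_\epsilon$ are bounded uniformly in $\epsilon$. Thus $\Div Z\ge|Z|^2-C$ everywhere. By \eqref{cacc} and Young's inequality,
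\[
\int\eta^2|Z(F)|^2\cJ\le C\int\eta^2\cJ+4\int\Lambda|\nabla\eta|^2 .
\]

Now $|\nabla(G_\epsilon\circ F)|\le|Z(F)|\sqrt{\Lambda\cJ}$. So $\nabla(G_\epsilon\circ F)$ is bounded in $L^1$ on each smaller concentric disc, uniformly in $\epsilon$. On the disc where $F=0$ we have $G_\epsilon\circ F=\log\log(1/\epsilon)\to\infty$. If $\beta$ were not zero almost everywhere, $G_\epsilon\circ F$ would stay bounded on a fixed set of positive measure. This would contradict the Poincar\'e inequality in $W^{1,1}$. Hence $b=0$.
\end{proof}

\end{document}
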